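\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
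\newcommand{\bH}{\mathbf{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\operatorname{id}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\ran}{\operatorname{ran}}

\begin{document}

\title[A Krull--Remak--Schmidt theorem for orbit equivalence]
{A Krull--Remak--Schmidt theorem for orbit equivalence relations of linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cP$ be the orbit equivalence relation of a free ergodic probability measure preserving (p.m.p.) action of a finitely generated linear group. We prove that if $\cP$ is not stable, then it is a finite product of prime equivalence relations, and the primes are unique up to order and stable isomorphism. If $\cP$ is stable, the same holds modulo the hyperfinite relation. In either case $\cP$ can be cancelled: for arbitrary non-stable ergodic p.m.p. equivalence relations $\cR$ and $\cS$, an isomorphism $\cR\times\cP\cong\cS\times\cP$ forces $\cR$ and $\cS$ to be stably isomorphic. We make no assumption on central sequences, on the amenable radical, or on discreteness. The results rest on refinement theorems for direct products, which hold although the factors need not be conjugate.
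\end{abstract}

\maketitle

\section{Introduction and statement of main results}

Let $\cT$ be the hyperfinite ergodic p.m.p. equivalence relation with infinite classes. Used without qualification, the word {\it relation} will mean a countable ergodic p.m.p. equivalence relation on a standard probability space. We write $\cR\sim\cS$ if $\cR$ and $\cS$ are stably isomorphic. Finite relations are allowed, and all of them are stably isomorphic to the one-point relation. This paper asks how much a direct product of relations remembers about its factors.

One form of the question is cancellation. Following Jones and Schmidt \cite{JS85}, a relation $\cR$ is {\it stable} if $\cR\cong\cR\times\cT$. Prompted by Popa's theorem on McDuff decompositions \cite{Po06}, Ioana and Spaas asked whether $\cR\times\cT\cong\cS\times\cT$ implies $\cR\sim\cS$ for non-stable $\cR$ and $\cS$. They proved this when $\cR$ is strongly ergodic \cite[Theorem G]{IS18}. Spaas then proved it when the full group of $\cR$ has no non-trivial central sequences \cite[Theorem A]{Sp21}.

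The other form is unique factorisation. An infinite relation $\cP$ is {\it prime} if $\cP\sim\cS_1\times\cS_2$ forces $\cS_1$ or $\cS_2$ to be finite. Zimmer \cite{Zi83} established primeness for actions of lattices in simple Lie groups. Unique factorisation theorems under various forms of negative curvature were obtained in \cite{MS06,Ho15,DHI16,Dr19}. The result closest to ours is due to Drimbe and Houdayer \cite{DH24}. They prove strong primeness for actions of Zariski dense discrete subgroups of simple algebraic groups, and deduce existence and uniqueness of prime factorisations for products of higher rank lattices.

The usual route to such theorems is to conjugate the factors of one decomposition into those of the other. In the presence of central sequences this can be impossible, as Example \ref{ex} shows. We prove that both forms of the question nevertheless have a positive answer for all actions of all finitely generated linear groups.

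\begin{definition}\label{linear}
A relation is {\it linear} if it is stably isomorphic to a direct factor of the orbit equivalence relation of a free ergodic p.m.p. action of a countable group $\Gamma$ with the following property: there is an amenable normal subgroup of $\Gamma$ whose quotient is a finitely generated subgroup of $\GL_{d_1}(K_1)\times\dots\times\GL_{d_m}(K_m)$, for some fields $K_1,\dots,K_m$.
\end{definition}

This class contains $\cT$ and is closed under finite products and direct factors. Our main result is a refinement theorem in which only one of the four factors is constrained.

\begin{main}\label{A}
Let $\cR_1,\cR_2,\cS_1,\cS_2$ be relations with $\cR_1\times\cR_2\sim\cS_1\times\cS_2$. Assume that this product is not stable and that at least one of the four relations is linear.

Then there are relations $\cU_{ij}$, $i,j\in\{1,2\}$, such that $\cR_i\sim\cU_{i1}\times\cU_{i2}$ and $\cS_j\sim\cU_{1j}\times\cU_{2j}$.
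\end{main}

Prime relations are not stable, and by a theorem of Marrakchi \cite{Ma17} neither are their finite products. We obtain the following.

\begin{mcor}\label{B}
\begin{enumerate}
\item Every infinite non-stable linear relation is stably isomorphic to a finite product of prime relations.
\item Let $\cP_1\times\dots\times\cP_n\sim\cQ_1\times\dots\times\cQ_m$, where all factors are prime and all but possibly one of the $\cP_i$ are linear. Then $n=m$ and, after a permutation, $\cP_i\sim\cQ_i$ for all $i$.
\item If a prime linear relation is, up to stable isomorphism, a direct factor of a finite product of non-stable relations, then the same is true for one of these relations.
\end{enumerate}
\end{mcor}

For the groups themselves the analogue of (2) fails, already among finitely generated torsion-free nilpotent groups \cite{Ba75}. For relations, uniqueness holds up to stable isomorphism but not up to conjugacy.

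\begin{example}\label{ex}
Let $\Gamma<\operatorname{SL}_5(\mathbb Z)$ consist of the block upper triangular matrices with diagonal blocks $1,g,1$, where $g\in\operatorname{SL}_3(\mathbb Z)$. This group has property (T) and infinite cyclic centre. Let $\cP$ and $\cQ$ be the relations given by the translation actions of $\Gamma$ and $\mathbb F_2$ on their profinite completions. They are not stable, since $\cP$ is strongly ergodic and $\mathbb F_2$ is not inner amenable. By Remark \ref{onefactor} they are prime.

A surjection of $\mathbb F_2$ onto the centre of $\Gamma$ extends to a continuous homomorphism $\pi:\widehat{\mathbb F}_2\to\widehat\Gamma$ with uncountable central image. Then $(x,w)\mapsto(\pi(w)x,w)$ is an automorphism of $\cP\times\cQ$. The $\cP$-class of $\pi(w)x$ is a function neither of $x$ alone nor of $w$ alone. Thus $\cP\times\cQ$ has two prime factorisations which are not conjugate under its full group, even after amplification. Compare \cite[Theorem B]{Ho15} for II$_1$ factors.
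\end{example}

Our second main result is a cancellation law. Here $\cP$ may be stable, and $\cR,\cS$ are not required to be linear. The case $\cP=\cT$ is the question of Ioana and Spaas.

\begin{main}\label{C}
Let $\cP$ be a linear relation and let $\cR,\cS$ be non-stable relations.

If $\cR\times\cP\sim\cS\times\cP$, then $\cR\sim\cS$.
\end{main}

A stable relation has no prime factorisation, but there is a substitute. As in \cite{IM19}, call a relation {\it semi-prime} if it is not hyperfinite and in each of its decompositions as a product of two relations one factor is hyperfinite.

\begin{main}\label{D}
Every stable linear relation which is not hyperfinite is isomorphic to a finite product of stable semi-prime relations. The factors are unique up to isomorphism and order.
\end{main}

The main tool involves no linearity. Suppose that $\cP\times\cN=\cP'\times\cN'$. We say that $\cP$ is {\it amenable relative to} $\cP'$ if the $\cN'$-coordinate can be moved within its $\cN'$-class so as to become almost invariant under any given finite subset of the full group of $\cP$ (see Section \ref{amen}).

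\begin{main}\label{E}
Let $\cP\times\cN=\cP'\times\cN'$. Assume that $\cP$ is not stable and is amenable relative to $\cP'$.
\begin{enumerate}
\item There is a relation $\cE$ with $\cN\sim\cE\times\cN'$.
\item If $\cN'$ is not stable, then $\cE$ can be chosen so that also $\cP'\sim\cP\times\cE$.
\item If $\cP'$ is not stable and is amenable relative to $\cP$, then $\cP\sim\cP'$ and $\cN\sim\cN'$.
\end{enumerate}
\end{main}

Spaas \cite[Theorem B]{Sp21} reached conclusions of this kind assuming that $\cP$ intertwines into $\cP'$. For full tensor factors of a von Neumann algebra, Isono and Marrakchi \cite[Lemma 5.2]{IM19} show that relative amenability implies intertwining. In Example \ref{ex} that implication fails, so the isomorphisms in Theorem \ref{E} have to be built in another way.

Our guide is Fitting's approach to the Krull--Remak--Schmidt theorem. Two direct decompositions of a group commute up to homomorphisms into the centre, and if the centre lies in the commutator subgroup then any composite of two such homomorphisms is trivial. Proposition \ref{key} is a measured version of the latter fact. It is deduced from Marrakchi's local characterisation of stability, using his idea of slicing elements of the full pseudogroup of a product \cite{Ma17}. We also encode a decomposition by a binary operation, as in \cite{CJT64}, and use the associated flip, as in \cite{IM19}.

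\begin{remark}
Linearity is used only through Theorem \ref{lintype}, and our results hold for the class of relations of {\it finite type} introduced in Definition \ref{ftype}. We do not know whether Theorem \ref{A} holds for all non-stable relations. We make no claim about the corresponding problems for II$_1$ factors.
\end{remark}

\subsection*{Organization of the paper}
Section 2 fixes terminology and collects elementary facts. Theorem \ref{E} is proved in Section 3. Section 4 contains the proofs of Theorem \ref{A} and Corollary \ref{B}, and Section 5 those of Theorems \ref{C} and \ref{D}. Section 6, which is independent of Sections 3--5, shows that linear relations have finite type.

\section{Preliminaries}

\subsection{Homomorphisms and decompositions}
We write $[\cR]$ and $[[\cR]]$ for the full group and the full pseudogroup, and view their elements as partial isometries in $L(\cR)$. Every countable Borel equivalence relation is generated by a countable group of Borel automorphisms \cite{FM77}.

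Some measures below will not be quasi-invariant. A {\it measured relation} is a countable Borel equivalence relation on a standard Borel space, together with any Borel probability measure $\mu$. It is {\it ergodic} if invariant Borel sets have measure $0$ or $1$. A {\it homomorphism} from it to a countable Borel equivalence relation is a Borel map which, on a conull set, sends related points to related points. We write $\xi\approx\xi'$ if $\xi(x)$ and $\xi'(x)$ are related for almost every $x$.

A homomorphism between measured relations is {\it generic} if the preimage of every conull invariant Borel set is conull. We will often use the following zero-one law. If the domain is ergodic and the target measure $\nu$ is quasi-invariant, then
\begin{equation}\label{01}
\xi\text{ is generic}\;\Longleftrightarrow\;\xi_*\mu\ll\nu\;\Longleftrightarrow\;\xi_*\mu\text{ is not singular to }\nu.
\end{equation}
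A homomorphism is {\it class-injective} if, on a conull set, it sends unrelated points to unrelated points. A {\it stable isomorphism} is a generic class-injective homomorphism with ergodic target. By the Lusin--Novikov theorem its domain is then ergodic, and it has a generic inverse up to $\approx$. For relations this is the usual notion.

A {\it decomposition} of a relation $\cG$ on $(X,\mu)$ is a stable isomorphism $(p,n):\cG\to\cP\times\cN$ onto a product of relations. If $\cG$ is infinite, we may amplify an infinite factor and modify $p,n$ up to $\approx$ so that $(p,n)$ becomes an isomorphism. We do this freely, and then use $p,n$ as coordinates on $X$. The word {\it typical} means ``outside a null set''.

\begin{lemma}\label{basic}
\begin{enumerate}
\item If a product of two measured relations is stably isomorphic to a relation, then so is each of them.
\item If $(p,n)$ and $(p,n')$ are decompositions of $\cG$, then $n\mapsto n'(p_0,n)$ is a stable isomorphism for typical $p_0$.
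\end{enumerate}
\end{lemma}

{\it Proof.} (1) Replace the measures $\lambda_1,\lambda_2$ by quasi-invariant convex combinations of their translates. This does not change the null invariant sets. The stable isomorphism restricts to a nonsingular isomorphism between sets of positive measure. Hence the product has an equivalent $\sigma$-finite invariant measure $f\cdot(\lambda_1\times\lambda_2)$. For typical $t$ the measure $f(\cdot,t)\lambda_1$ is invariant, and we restrict it to a set of finite positive measure. The second factor is treated in the same way.

(2) The map $(p,n)\mapsto(p,n'(p,n))$ is class-injective and has absolutely continuous image measure. By Fubini's theorem both properties pass to typical slices. \hfill$\blacksquare$

\begin{theorem}[{\cite[Theorems B and 2.1]{Ma17}}]\label{Mar}
A product of two relations is stable if and only if one of them is stable. If an infinite relation $\cP$ on $(Y,\eta)$ is not stable, then there are a finite set $K_0\subset[[\cP]]$ and $\kappa>0$ such that
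$$\eta(\dom v\,\triangle\ran v)\leq\kappa\sum_{u\in K_0}\|vu-uv\|_2^2,\quad\text{for all }v\in[[\cP]].$$
\end{theorem}

\subsection{Relative amenability}\label{amen}
All cocycles take values in countable groups, and $c\simeq c'$ means that $c$ and $c'$ are cohomologous. The {\it kernel} of a homomorphism $\zeta$ on $\cG$ is $\{(x,x')\in\cG\mid\zeta(x)=\zeta(x')\}$. The kernel of a cocycle $c$ is $\{(x,x')\in\cG\mid c(x,x')=e\}$. Kernels need not be ergodic.

Let $\xi$ be a homomorphism on $\cG$, and let $\zeta$ be a homomorphism or a cocycle on $\cG$. We write $\xi\lessdot\zeta$ if there are Borel maps $\xi_k\approx\xi$ such that, for almost every $x$ and every $x'$ in the $\ker\zeta$-class of $x$, we have $\xi_k(x)=\xi_k(x')$ for all large $k$. By the Borel--Cantelli lemma, this means that for every finite $K\subset[\ker\zeta]$ and $\eps>0$ there is $\xi'\approx\xi$ with
$$\mu(\{x\mid\xi'(hx)\neq\xi'(x)\})<\eps,\quad\text{for all }h\in K.$$
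It suffices to take $K$ in a subgroup which generates $\ker\zeta$. Given decompositions $(p,n)$ and $(p',n')$, we say that $\cP$ is {\it amenable relative to} $\cP'$ if $n'\lessdot n$.

\begin{lemma}\label{rules}
\begin{enumerate}
\item The condition $\xi\lessdot\zeta$ is unchanged if $\zeta$ is replaced by an equivalent homomorphism or a cohomologous cocycle.
\item If $\xi\lessdot f\circ\zeta$ for a homomorphism or cocycle $f$, then $\xi\lessdot\zeta$. If $\xi\lessdot\zeta$, then $f\circ\xi\lessdot\zeta$ for every homomorphism $f$ defined on an invariant set which almost surely contains $\xi$.
\item The condition is preserved by precomposition with a generic homomorphism between relations, and by fixing a typical value of one coordinate of a product.
\item If $d$ is a cocycle on a relation $\cP$ with hyperfinite kernel and $\xi:\cG\to\cP$ is generic, then $\xi\lessdot d\circ\xi$.
\end{enumerate}
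\end{lemma}

{\it Proof.} For (1), there is a countable Borel partition $(X_i)$ on each piece of which the kernels of $\zeta$ and of its replacement $\zeta'$ agree. Choose in a Borel way a point $r(x)$ in the $\ker\zeta'$-class of $x$, lying in the first piece which this class meets. Then $r$ is nonsingular and maps $\ker\zeta'$ into $\ker\zeta$, so the maps $\xi_k\circ r$ work for $\zeta'$. Parts (2) and (3) follow from the definition, \eqref{01} and Fubini's theorem. For (4), compose $\xi$ with selectors for an increasing sequence of finite equivalence relations exhausting $\ker d$. \hfill$\blacksquare$

\subsection{Prime cocycles}
Let $y:\cG\to\cS$ be a coordinate of a decomposition. A cocycle $c$ on $\cG$ {\it descends to} $\cS$ if $c\simeq d\circ y$ for some cocycle $d$ on $\cS$.

\begin{definition}\label{ftype}
A cocycle $c$ on a relation $\cP$ is {\it prime} if for every relation $\cR$ and every decomposition $\cR\times\cP\to\cS_1\times\cS_2$, the pull-back of $c$ descends to $\cS_1$ or to $\cS_2$. We say that $\cP$ has {\it finite type} if it has finitely many prime cocycles whose joint kernel is hyperfinite.
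\end{definition}

Cohomologous cocycles have the same kernel on the pieces of a countable partition. So hyperfiniteness of the kernel depends only on the cohomology class, and finite type is invariant under stable isomorphism.

\begin{lemma}\label{perm}
A product $\cP=\cP_1\times\dots\times\cP_n$ has finite type if and only if every $\cP_i$ has. If $r$ prime cocycles witness this for $\cP$, then at most $r$ of the $\cP_i$ are not hyperfinite.
\end{lemma}

{\it Proof.} The pull-back to $\cP$ of a prime cocycle on $\cP_i$ is prime, which gives one implication. Next, suppose that a prime cocycle on $\cQ\times\cQ'$ descends to a cocycle $d$ on $\cQ$. Given a decomposition $(y_1,y_2)$ of $\cR\times\cQ$, apply primeness to the decomposition $(y_1,(y_2,q'))$ of $\cR\times\cQ\times\cQ'$ and then fix a typical $q'$. This shows that $d$ is prime.

By induction, each of the $r$ cocycles descends to a prime cocycle on some $\cP_i$. After this change the joint kernel is a product of kernels, one in each $\cP_i$, so all of these are hyperfinite. In particular, a factor which receives no cocycle is hyperfinite. \hfill$\blacksquare$

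\begin{theorem}\label{lintype}
Every linear relation has finite type.
\end{theorem}

The proof is given in Section 6.

\section{Proof of Theorem \ref{E}}

Throughout this section, $(p,n):\cG\to\cP\times\cN$ and $(p',n'):\cG\to\cP'\times\cN'$ are decompositions with $n'\lessdot n$. We write points of $X$ as $x=(p,n)=\langle p',n'\rangle$, and let $[\cP]$ act on the coordinate $p$. On the relation $\cP'\times\cN'\times\cN'=\cG\times\cN'$ we consider the two homomorphisms
\begin{equation}\label{two}
x=\langle p',n'\rangle\quad\text{and}\quad\tilde x=\langle p',\tilde n'\rangle.
\end{equation}

The first lemma produces many ways of moving the coordinate $n'$ which almost commute with a given finite subset of $[\cP]$. Let $\Lambda$ be a countable group generating $\cN'$ on its underlying space $(Y,\nu)$.

\begin{lemma}\label{move}
Assume that $\cN'$ is infinite. Let $K\subset[\cP]$ be finite, let $\mathcal F$ be a finite family of Borel subsets of $X$, and let $\eps>0$. There are Borel maps $\phi:X\to Y$ and $\lambda:X\to\Lambda$ with $n'(x)=\lambda(x)\phi(x)$, a countable family $\cC$ of disjoint Borel subsets of $X$, and a finite partition $\cD$ of $Y$ into sets of equal measure, such that the points $x^y:=\langle p'(x),\lambda(x)y\rangle$ satisfy the following.
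\begin{enumerate}
\item On each $C\in\cC$, the map $\lambda$ and the indicator functions of the sets in $\mathcal F$ are constant. If $x,x^y\in C$, then $\phi(hx)=\phi(x)$ and $(hx)^y=h(x^y)$ for all $h\in K$.
\item If $x$ has law $\mu$ and $y$ is uniformly distributed in the $\cD$-cell of $\phi(x)$, then $x$ and $x^y$ lie in the same member of $\cC$ with probability greater than $1-\eps$.
\end{enumerate}
\end{lemma}

{\it Proof.} Since $n'\lessdot n$, we can choose $\phi\approx n'$ so that $X_0=\{x\mid\phi(hx)=\phi(x)\text{ for all }h\in K\}$ has measure greater than $1-\eps$. Choose $\lambda$ with $n'=\lambda\phi$, and fix a countable group generating $\cP'$. Let $\cC$ be a countable partition of $X_0$ on whose pieces the indicator functions are constant and
$$\lambda(x)=\lambda_0,\qquad\lambda(hx)=\lambda_h,\qquad p'(hx)=\gamma_hp'(x)\qquad(h\in K),$$
for group elements $\lambda_0,\lambda_h,\gamma_h$ depending only on the piece. On such a piece $hx=\langle\gamma_hp'(x),\lambda_h\phi(x)\rangle$. If $x$ and $x^y$ both belong to it, then $\phi(x^y)=y$, and hence $h(x^y)=\langle\gamma_hp'(x),\lambda_hy\rangle=(hx)^y$. This proves (1).

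Let $\cD_k$ be a refining and generating sequence of partitions of $Y$ into sets of equal measure. For $\cD=\cD_k$, the probability that $x$ and $x^y$ both lie in $C$ is $\langle(1\otimes E_{\lambda_0\cD_k})1_C,1_C\rangle$, where $E$ denotes conditional expectation. This tends to $\mu(C)$, so (2) holds for large $k$. \hfill$\blacksquare$

The next proposition is the heart of the paper. It says that the change in the coordinate $p$ caused by resampling $n'$ is invisible to every homomorphism which is amenable along $\cP$.

\begin{proposition}\label{key}
Assume that $\cP$ is not stable. In the notation \eqref{two}, put $m=(p(\tilde x),n(x))$.

Then $m:\cG\times\cN'\to\cG$ is generic, and $\psi(m)\approx\psi(x)$ for every homomorphism $\psi$ on $\cG$ with $\psi\lessdot n$.
\end{proposition}

{\it Proof.} If $\cP$ or $\cN'$ is finite, then $m\approx x$. So assume that both are infinite, and take $K_0$ and $\kappa$ from Theorem \ref{Mar}. Write each element of $K_0$ as $h1_E$ with $h\in[\cP]$. Let $K$ consist of these $h$, and let $\mathcal F$ consist of the sets $p^{-1}(E)$. Put $M=6\kappa|K_0|+2$ and fix $0<\eps<1/(4M)$.

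Choose $\chi\approx\psi$ with $\mu(\{x\mid\chi(hx)\neq\chi(x)\})<\eps$ for all $h\in K$, and apply Lemma \ref{move}. Let $\Pi$ be the law of the pair $(x,x^y)$ in part (2) of that lemma. We view it as a law for $(x,\tilde x)$. It is absolutely continuous with respect to the product measure on $\cG\times\cN'$.

{\bf Claim.} If $F=\chi^{-1}(B)$ for a Borel set $B$, then, in total variation norm,
\begin{equation}\label{TV}
\|m_*(1_{\{x\in F\}}\Pi)-1_F\mu\|\leq M\eps.
\end{equation}

{\it Proof of the claim.} The group $[\cN']$ is weakly dense in $\operatorname{Aut}(Y,\nu)$. By approximating the powers of a transformation which preserves each cell of $\cD$ and is mixing on it, we find $v_j\in[\cN']$ whose Koopman operators converge weakly to $E_{\cD}$. Define $V_j(x)=x^{v_j\phi(x)}$. On the set $\{\lambda=\gamma\}$ this map is $\id\times\gamma v_j\gamma^{-1}$ in the coordinates $\langle p',n'\rangle$. Therefore
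\begin{equation}\label{weak}
\mu(A\cap V_j^{-1}A')\to\Pi(x\in A,\ \tilde x\in A'),\quad\text{for all Borel }A,A'\subset X.
\end{equation}
Let $G_j$ be the set of $x$ such that $x$ and $V_jx$ lie in the same member of $\cC$. By \eqref{weak} and Fatou's lemma, $\mu(G_j)>1-\eps$ for large $j$. Fix such a $j$.

The map $V_j$ is injective on $G_j$, so its restriction $V$ to $G_j\cap F$ belongs to $[[\cG]]$. It commutes with the indicator functions of the sets in $\mathcal F$. For $h\in K$, Lemma \ref{move}(1) shows that the partial maps $Vh$ and $hV$ agree at every $x$ with $x,hx\in G_j$ and $\chi(hx)=\chi(x)$. The remaining points have measure at most $3\eps$. Hence
$$\|V(u\otimes1)-(u\otimes1)V\|_2^2\leq6\eps,\quad\text{for all }u\in K_0.$$

For $(n,n_1)\in\cN$, define the slice $V_{n,n_1}\in[[\cP]]$ by $V(p,n)=(V_{n,n_1}p,n_1)$. The left side of the last inequality equals $\int\sum_{n_1}\|V_{n,n_1}u-uV_{n,n_1}\|_2^2\,\mathrm dn$. Put $m_j(x)=(p(V_jx),n(x))$. The measures $1_{G_j\cap F}\mu$ and $(m_j)_*(1_{G_j\cap F}\mu)$ have densities
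$$\sum_{n_1}1_{\dom V_{n,n_1}}(p)\quad\text{and}\quad\sum_{n_1}1_{\ran V_{n,n_1}}(p),$$
respectively. Theorem \ref{Mar}, applied to every slice, shows that their distance is at most $6\kappa|K_0|\eps$. Thus $\|(m_j)_*(1_F\mu)-1_F\mu\|\leq M\eps$.

By \eqref{weak}, the measures $(m_j)_*(1_F\mu)$ converge to $m_*(1_{\{x\in F\}}\Pi)$ on every rectangle in the coordinates $(p,n)$. The total variation norm can be computed on finite partitions into rectangles, so \eqref{TV} follows. \hfill$\square$

Taking $F=X$ shows that $m_*\Pi$ is not singular to $\mu$. The same then holds for the image of the product measure, so $m$ is generic by \eqref{01}.

Next, \eqref{TV} gives $\Pi(\chi(x)\in B,\ \chi(m)\notin B)\leq M\eps$ for every $B$. Average this over all unions $B$ of cells of a finite partition of the target of $\chi$, and then refine the partition. We obtain $\Pi(\chi(x)\neq\chi(m))\leq4M\eps<1$. Since $m$ is generic, $\psi(m)$ is a homomorphism and $\psi(m)\approx\chi(m)$. So the invariant set on which $\psi(m)$ is related to $\psi(x)$ has positive product measure. By ergodicity it is conull. \hfill$\blacksquare$

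\begin{proposition}\label{swap}
Assume that $\cP$ and $\cP'$ are not stable, and that both $n'\lessdot n$ and $n\lessdot n'$.

Then $(p',n)$ and $(p,n')$ are decompositions of $\cG$. In particular, $\cP\sim\cP'$ and $\cN\sim\cN'$.
\end{proposition}

{\it Proof.} Proposition \ref{key}, with $\psi=n'$, gives
\begin{equation}\label{nil}
n'\big(p(\tilde x),n(x)\big)\approx n'(x).
\end{equation}
Fix a typical $\tilde n'$. The left side is then a homomorphism of the pair $(p'(x),n(x))$. So, on a conull set, the classes of $p'(x)$ and $n(x)$ determine the class of $n'(x)$, and hence that of $x$. This means that $(p',n)$ is class-injective.

By \eqref{nil} we also have $(p(m),n'(m))\approx(p(\tilde x),n'(x))$. The two terms on the right are independent, so their joint law is the product measure. Let $B$ be a conull invariant set for $\cP\times\cN'$. Then $m$ almost surely lies in the invariant set $(p,n')^{-1}(B)$. As $m$ is generic, this set is not null, so it is conull. Thus $(p,n')$ is generic.

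Exchanging the two decompositions shows that $(p,n')$ is class-injective and $(p',n)$ is generic. The last assertion follows from Lemma \ref{basic}(2). \hfill$\blacksquare$

\begin{proposition}\label{exch}
Assume that $\cP$ is not stable. For $n_0'$ and $p_0$ typical, put $\pi(p')=p\langle p',n_0'\rangle$ and $q(n)=n'(p_0,n)$.
\begin{enumerate}
\item The pair $(\pi\circ p',n)$ is a decomposition of $\cG$.
\item There is a decomposition of $\cN$ of the form $(f,q):\cN\to\cE\times\cN'$.
\item If $\cN'$ is not stable, then there is a decomposition of $\cP'$ of the form $(\pi,e):\cP'\to\cP\times\cE'$, and $\cN\sim\cE'\times\cN'$.
\end{enumerate}
\end{proposition}

{\it Proof.} Consider the following two decompositions of $\cG\times\cN'$ onto $\cP\times(\cN\times\cN')$:
\begin{equation}\label{dec}
\big(p(x),(n(x),\tilde n')\big)\quad\text{and}\quad\big(p(\tilde x),(n(\tilde x),n'(x))\big).
\end{equation}
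They are exchanged by the involution which swaps $n'$ and $\tilde n'$.

{\bf Claim.} $(n(\tilde x),n'(x))\lessdot(n(x),\tilde n')$.

{\it Proof of the claim.} The kernel of the right side is generated by $[\cP]$ acting on $x$. For $n'(x)$ the assertion is our hypothesis. If $\cN'$ is finite, then $n(\tilde x)\approx n(x)$ and we are done. Otherwise, given $K\subset[\cP]$ finite and $\eps>0$, apply Lemma \ref{move}. The cells of $\cD$ have equal measure and $\cN'$ is ergodic. So for each $D\in\cD$ there is a map $r_D:Y\to D$ which preserves $\cN'$-classes and sends $\nu$ to the normalised restriction of $\nu$ to $D$. Put
$$\Phi(x,\tilde n')=n(x^y),\quad\text{where }y=r_D(\tilde n')\text{ and }\phi(x)\in D.$$
Then $\Phi\approx n(\tilde x)$. With probability greater than $1-\eps$, the points $x$ and $x^y$ lie in the same member of $\cC$. In that case, for every $h\in K$, the point $hx$ gives the same $y$, and
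$$\Phi(hx,\tilde n')=n((hx)^y)=n(h(x^y))=n(x^y)=\Phi(x,\tilde n').$$
This proves the claim. \hfill$\square$

The involution gives the reverse relative amenability. So Proposition \ref{swap} applies to \eqref{dec}, and
\begin{equation}\label{dec2}
\big(p(\tilde x),(n(x),\tilde n')\big)\quad\text{and}\quad\big(p(x),(n(\tilde x),n'(x))\big)
\end{equation}
are decompositions of $\cG\times\cN'$. Fixing $\tilde n'=n_0'$ in the first one and using Lemma \ref{basic}(2) proves (1).

For (2), fix $p(x)=p_0$ in the second one. We obtain a stable automorphism $(n,\tilde n')\mapsto(n(\tilde x),q(n))$ of $\cN\times\cN'$. By \eqref{nil} with $x$ and $\tilde x$ exchanged, $q(n(\tilde x))\approx\tilde n'$. Hence the inverse automorphism has, up to $\approx$, the form
$$(s,t)\mapsto(G(s,t),q(s)),\quad\text{where }q(G(s,t))\approx t.$$
Disintegrate the measure of $\cN$ over $q$, with fibre measures $\mu^y$. For $y$ typical with respect to the law of $q$, the map $G:(\cN,\mu^y)\times\cN'\to\cN$ is class-injective and has absolutely continuous image measure. It is therefore a stable isomorphism, and its inverse has second coordinate $q$. By Lemma \ref{basic}(1), we can replace $(\cN,\mu^y)$ by a relation $\cE$.

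For (3), apply (2) with $(n',p')$ as the first decomposition and $(n,\pi\circ p')$ as the second. This is allowed because $\cN'$ is not stable and $\pi\circ p'\lessdot p'$. It shows that $\pi$ is a coordinate of a decomposition $(\pi,e):\cP'\to\cP\times\cE'$. Now $(\pi\circ p',n)$ and $(\pi\circ p',(e\circ p',n'))$ are both decompositions of $\cG$. Lemma \ref{basic}(2) gives $\cN\sim\cE'\times\cN'$. \hfill$\blacksquare$

\subsection*{Proof of Theorem \ref{E}}
Parts (1) and (2) are contained in Proposition \ref{exch}, and part (3) is Proposition \ref{swap}. \hfill$\blacksquare$

\section{Proofs of Theorem \ref{A} and Corollary \ref{B}}

We first show that a splitting of the cocycles on $\cP$ gives a splitting of $\cP$ itself. Only the complementary factor is assumed to be non-stable.

\begin{proposition}\label{split}
Let $(a,z):\cG\to\cR\times\cP$ and $(y_1,y_2):\cG\to\cS_1\times\cS_2$ be decompositions, with $\cR$ not stable. Let $c=(c_1,c_2)$ be a cocycle on $\cP$ with hyperfinite kernel, such that $c_j\circ z$ descends to $\cS_j$ for $j=1,2$.

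Then there are a decomposition $(u_1,u_2):\cP\to\cU_1\times\cU_2$ and cocycles $d_j$ on $\cU_j$ with hyperfinite kernels such that $c_j\simeq d_j\circ u_j$. Moreover, $u_j\circ z\lessdot y_j$.
\end{proposition}

{\it Proof.} For $x,x'\in X$, let $x*x'$ be the point with coordinates $y_1(x)$ and $y_2(x')$. The flip $\sigma(x,x')=(x*x',x'*x)$ is an involutive automorphism of $\cG\times\cG$. As cocycles on $\cG\times\cG$, the hypothesis gives
\begin{equation}\label{labels}
c_1\circ z(x*x')\simeq c_1\circ z(x)\quad\text{and}\quad c_2\circ z(x*x')\simeq c_2\circ z(x').
\end{equation}
Since $z(x*x')\lessdot c\circ z(x*x')$ by Lemma \ref{rules}(4), we deduce that
\begin{equation}\label{H}
z(x*x')\lessdot(z(x),z(x')).
\end{equation}
Put $A=(a(x),a(x'))$, $Z=(z(x),z(x'))$ and $(A^*,Z^*)=(A,Z)\circ\sigma$. Then \eqref{H} gives $Z^*\lessdot Z$, and composing with $\sigma$ gives $Z\lessdot Z^*$. The relation $\cR\times\cR$ is not stable by Theorem \ref{Mar}. By Proposition \ref{swap} and Lemma \ref{basic}(2),
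\begin{equation}\label{block}
\text{for typical }A,\text{ the map }Z\mapsto Z^*\text{ is a stable automorphism of }\cP\times\cP.
\end{equation}

For a point $a_0$ of $\cR$ and a point $o$ of $\cG$, define
$$u_1(z)=z\big((a_0,z)*o\big)\quad\text{and}\quad u_2(z)=z\big(o*(a_0,z)\big).$$
For typical $(a_0,o)$ these are homomorphisms from $\cP$ to itself. The pair $(u_1,u_2)$ is class-injective by \eqref{block}, and $c_j\circ u_j\simeq c_j$ by \eqref{labels}. We must show that $u_1$ and $u_2$ are independent on invariant sets.

Apply Proposition \ref{key} with $(p,n)=(A^*,Z^*)$, $(p',n')=(A,Z)$ and
$$\psi(x,x')=\big(z((x*x')*o),\ z(o*(x*x'))\big)=\big(z(x*o),\ z(o*x')\big).$$
For typical $o$ we have $\psi\lessdot Z^*$, by \eqref{H} and Lemma \ref{rules}(3). Let $\tilde x,\tilde x'$ have the same $a$-coordinates as $x,x'$, and independent $z$-coordinates $\tilde Z$. Put
$$a_0=a(\tilde x*\tilde x')\quad\text{and}\quad\zeta=z(x*x').$$
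The point $m=(m_1,m_2)$ of Proposition \ref{key} satisfies $m_1*m_2=(a_0,\zeta)$. So its conclusion reads
\begin{equation}\label{indep}
(u_1(\zeta),u_2(\zeta))\approx\big(z(x*o),\ z(o*x')\big).
\end{equation}

Now fix typical values of $A$, $\tilde Z$ and $o$. Then $(a_0,o)$ is fixed, and it is typical because its law is the product measure. As a function of $Z$, the homomorphism $\zeta$ is generic by \eqref{block}. The two terms on the right of \eqref{indep} are homomorphisms of $z(x)$ and of $z(x')$, respectively. Let $\lambda_1,\lambda_2$ be their laws. The measured relation $(\cP,\lambda_1)\times(\cP,\lambda_2)$ is ergodic, as it is an image of $\cP\times\cP$.

If $B$ is a conull invariant set for it, then \eqref{indep} shows that $\zeta$ almost surely lies in $(u_1,u_2)^{-1}(B)$. This invariant set is therefore conull. We conclude that
$$(u_1,u_2):\cP\to(\cP,\lambda_1)\times(\cP,\lambda_2)$$
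is a stable isomorphism. By Lemma \ref{basic}(1), $(\cP,\lambda_j)$ is stably isomorphic to a relation $\cU_j$.

We now regard $u_j$ as a map into $\cU_j$, and let $d_j$ be the cocycle on $\cU_j$ obtained from $c_j$ on $(\cP,\lambda_j)$. Then $c_j\simeq d_j\circ u_j$. Hence $\ker d_1\times\ker d_2$ is hyperfinite, and so is each $\ker d_j$. Finally, $u_j\circ z\lessdot d_j\circ u_j\circ z\simeq c_j\circ z$, and the last cocycle descends to $\cS_j$. Lemma \ref{rules} gives $u_j\circ z\lessdot y_j$. \hfill$\blacksquare$

\subsection*{Proof of Theorem \ref{A}}
By symmetry and Theorem \ref{lintype}, we may assume that $\cR_2$ has finite type. Put $\cG=\cR_1\times\cR_2$. No direct factor of $\cG$ is stable. Divide the prime cocycles of $\cR_2$ into a tuple $c_1$ which descends to $\cS_1$ and a tuple $c_2$ which descends to $\cS_2$. By Proposition \ref{split}, we can identify $\cG$ with $\cR_1\times\cU_{21}\times\cU_{22}$, with coordinates $(a,u_1,u_2)$, in such a way that $u_j\lessdot y_j$.

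Apply Proposition \ref{exch}(3) with $(p,n)=(y_2,y_1)$ and $(p',n')=((a,u_2),u_1)$. We obtain a relation $\cU_{11}$ with $\cS_1\sim\cU_{11}\times\cU_{21}$, and a decomposition
$$(\pi,e):\cR_1\times\cU_{22}\to\cS_2\times\cU_{11},\quad\text{where }\pi(a,u_2)=y_2(a,u_1^0,u_2)$$
for a typical point $u_1^0$. Since $u_2\lessdot y_2$, Lemma \ref{rules}(3) gives $u_2\lessdot\pi$ on $\cR_1\times\cU_{22}$. Apply Proposition \ref{exch}(3) again, with $(p,n)=(e,\pi)$ and $(p',n')=(a,u_2)$. This yields a relation $\cU_{12}$ with $\cR_1\sim\cU_{11}\times\cU_{12}$ and $\cS_2\sim\cU_{12}\times\cU_{22}$. \hfill$\blacksquare$

\subsection*{Proof of Corollary \ref{B}}
An infinite direct factor of a non-stable relation is not hyperfinite. So Lemma \ref{perm} bounds the number of infinite factors in any decomposition of a non-stable linear relation. A decomposition with the largest possible number of them is a prime factorisation. This proves (1).

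Let $\cP$ be prime and linear, and suppose that $\cP\times\cR\sim\cS_1\times\dots\times\cS_m$ is not stable. We claim that for some $j$ and some relation $\cE$,
\begin{equation}\label{euclid}
\cS_j\sim\cP\times\cE\quad\text{and}\quad\cR\sim\cE\times\prod_{i\neq j}\cS_i.
\end{equation}
Apply Theorem \ref{A} to $\cP\times\cR\sim\cS_1\times\prod_{i>1}\cS_i$. One of $\cU_{11},\cU_{12}$ is finite. If $\cU_{12}$ is finite, take $j=1$ and $\cE=\cU_{21}$. Otherwise $\cS_1\sim\cU_{21}$ and $\prod_{i>1}\cS_i\sim\cP\times\cU_{22}$, and we use induction on $m$.

Together with Theorem \ref{Mar}, this proves (3). If $\cS_j$ is prime, then $\cE$ is finite. So (2) follows by removing the linear factors $\cP_i$ one at a time. \hfill$\blacksquare$

\section{Proofs of Theorems \ref{C} and \ref{D}}

Write $\cR\equiv\cS$ if $\cR\times\cT\cong\cS\times\cT$. This is implied by $\cR\sim\cS$. The relations equivalent to the one-point relation are exactly the hyperfinite ones.

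For a cocycle $c$ on $\cG$, let $\cG[c]$ denote the ergodic component of $\ker c$ at a typical point $x$. Cohomologous cocycles have the same kernel on the pieces of a countable partition. So, for almost every $x$, the stable isomorphism class of $\cG[c]$ depends only on the cohomology class of $c$. If $\cG=\cP\times\cN$ and $c,c'$ descend to $\cP,\cN$ respectively, then
$$\cG[c,c']\sim\cP[c]\times\cN[c'].$$
Here the components are taken at the coordinates of $x$, and we use the same letter for a cocycle and a chosen descent. Below, all components are taken at one typical point.

\begin{proposition}\label{modT}
Let $\cR_1\times\cR_2\sim\cS_1\times\cS_2$, where $\cR_2$ and $\cS_2$ have finite type. Assume that $\cR_1$ and $\cS_1$ either both have finite type or are both non-stable.

Then there are relations $\cU_{ij}$ such that $\cR_i\equiv\cU_{i1}\times\cU_{i2}$ and $\cS_j\equiv\cU_{1j}\times\cU_{2j}$.
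\end{proposition}

{\it Proof.} Write $\cG=\cR_1\times\cR_2=\cS_1\times\cS_2$, with coordinates $(x_1,x_2)$ and $(y_1,y_2)$. Pull back to $\cG$ the prime cocycles of all the factors assumed to have finite type. Each descends to some $\cR_i$ and to some $\cS_j$, one of which is the factor it came from. Let $c_{ij}$ be the tuple of those assigned to $(i,j)$ in this way. Then $(c_{21},c_{22})$ has hyperfinite kernel on $\cR_2$, and $(c_{12},c_{22})$ has hyperfinite kernel on $\cS_2$. Put
$$\cU_{11}=\cG[c_{12},c_{21},c_{22}],\qquad\cU_{12}=\cS_2[c_{22}],\qquad\cU_{21}=\cR_2[c_{22}].$$
We have $\cU_{11}\sim\cS_1[c_{21}]\times\cS_2[c_{12},c_{22}]\equiv\cS_1[c_{21}]$, and so
$$\cR_1\equiv\cR_1\times\cR_2[c_{21},c_{22}]\sim\cG[c_{21},c_{22}]\sim\cS_1[c_{21}]\times\cS_2[c_{22}]\equiv\cU_{11}\times\cU_{12}.$$
Symmetrically, $\cS_1\equiv\cU_{11}\times\cU_{21}$. It remains to find $\cU_{22}$.

{\bf Case 1.} $\cR_1$ and $\cS_1$ have finite type.

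Now $\cR_1[c_{11},c_{12}]$ and $\cS_1[c_{11},c_{21}]$ are hyperfinite too. Put $\cU_{22}=\cG[c_{11},c_{12},c_{21}]\equiv\cS_2[c_{12}]$. Computing $\cG[c_{11},c_{12},c_{22}]$ in both decompositions gives $\cS_1[c_{11}]\equiv\cU_{21}$. Hence
$$\cR_2\equiv\cG[c_{11},c_{12}]\sim\cS_1[c_{11}]\times\cS_2[c_{12}]\equiv\cU_{21}\times\cU_{22}.$$
Symmetrically, $\cS_2\equiv\cU_{12}\times\cU_{22}$.

{\bf Case 2.} $\cR_1$ and $\cS_1$ are not stable.

Apply Proposition \ref{split} to $\cS_1\times\cS_2$, the cocycle $(c_{12},c_{22})$ and the decomposition $(x_1,x_2)$. We obtain a decomposition $(v_1,v_2):\cS_2\to\cV_1\times\cV_2$ such that $v_2\lessdot x_2$ and $c_{22}\simeq d\circ v_2$, where $\ker d$ is hyperfinite. Thus $\cU_{12}\sim\cV_1\times\cV_2[d]\equiv\cV_1$.

Next apply Proposition \ref{exch}(2) with $(p,n)=(x_1,x_2)$ and $(p',n')=((y_1,v_1),v_2)$. It gives a decomposition $(f,q):\cR_2\to\cE\times\cV_2$, where $q$ is the restriction of $v_2$ to a typical value of $x_1$. On $\cR_2$ we then have $c_{22}\simeq d\circ q$, so $\cU_{21}\sim\cE\times\cV_2[d]\equiv\cE$. We can take $\cU_{22}=\cV_2$. \hfill$\blacksquare$

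\subsection*{Proof of Theorem \ref{D}}
Let $\mathfrak M$ be the commutative monoid of $\equiv$-classes of relations of finite type. By Lemma \ref{perm} it is closed under taking factors, and each element has a bound on the length of its factorisations into non-trivial elements. A product is trivial only if both factors are. So every element is a finite product of irreducible elements.

Proposition \ref{modT} gives refinement in $\mathfrak M$. The argument for \eqref{euclid} and Corollary \ref{B}(2) then shows that the irreducible factors are unique. Thus $\mathfrak M$ is a free commutative monoid. Each class contains exactly one stable relation up to isomorphism, and the class is irreducible exactly when that relation is semi-prime. Theorem \ref{lintype} completes the proof. \hfill$\blacksquare$

\subsection*{Proof of Theorem \ref{C}}
By Theorem \ref{lintype} and Proposition \ref{modT}, there are relations $\cU_{ij}$ with
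$$\cR\equiv\cU_{11}\times\cU_{12},\qquad\cS\equiv\cU_{11}\times\cU_{21},\qquad\cU_{21}\times\cU_{22}\equiv\cP\equiv\cU_{12}\times\cU_{22}.$$
The last equality holds in the free commutative monoid $\mathfrak M$, so $\cU_{12}\equiv\cU_{21}$. Hence $\cR\times\cT\cong\cS\times\cT$. Let $n,n'$ be the two $\cT$-coordinates of this product. Lemma \ref{rules}(4), with $d$ trivial, gives $n'\lessdot n$ and $n\lessdot n'$. By Proposition \ref{swap}, $\cR\sim\cS$. \hfill$\blacksquare$

\section{Linear relations have finite type}

In this section we prove Theorem \ref{lintype}. As in \cite{Zi83,DH24}, we use the action of an algebraic group on measures. Discreteness is not needed, because the invariant measures will be produced from elements of a full group which are close to the identity. We use two known results.

\begin{theorem}[{\cite[Section 3.2]{Zi84}, \cite{Sh99}, \cite[Theorem 1.7 and Proposition 1.9]{BDL17}}]\label{alg}
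Let $\bH$ be a linear algebraic group over a local field $k$, and let $W$ be a finite-dimensional representation defined over $k$.
\begin{enumerate}
\item The space of $\bH(k)$-orbits in $\Prob(\mathbb P(W))$ is countably separated.
\item If no non-trivial element of $\bH(\bar k)$ fixes every point in the support of $\beta\in\Prob(\mathbb P(W))$, then the stabiliser of $\beta$ in $\bH(k)$ is compact.
\end{enumerate}
\end{theorem}

\begin{lemma}[{\cite[Lemma 2.1]{BG07}}]\label{BG}
If $I$ is an infinite subset of a finitely generated integral domain, then the domain embeds into a local field in which $I$ is unbounded.
\end{lemma}

Call a linear algebraic group $\bH$ {\it elementary semisimple} if $\bH^0$ is non-trivial and semisimple, its centraliser in $\bH$ is trivial, and its simple factors are permuted transitively by $\bH$. These conditions refer to points over an algebraically closed field, and are insensitive to the choice of that field. They imply that $\bH^0$ is perfect and that every non-trivial normal subgroup of $\bH$ contains $\bH^0$.

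\begin{proposition}\label{primecoc}
Let $\bH$ be elementary semisimple over a local field $k$, and let $\rho:\Gamma\to\bH(k)$ be a homomorphism whose image $\Lambda$ is Zariski dense and not relatively compact. Let $\Gamma\curvearrowright Z$ be a free p.m.p. action such that $\rho^{-1}(\bH^0)$ acts ergodically.

Then the cocycle $c(gz,z)=\rho(g)\in\Lambda$ on $\cP=\cR(\Gamma\curvearrowright Z)$ is prime.
\end{proposition}

{\it Proof.} Let $\cG=\cR\times\cP=\cS_1\times\cS_2$ act on $(X,\mu)$, with coordinates $(y_1,y_2)$ for the second decomposition. Regard $c$ as a cocycle on $\cG$, and let $\Gamma$ act on $X$ through $Z$. A map $\theta$ from $X$ to a $\Lambda$-space is {\it equivariant} for a subequivalence relation if $\theta(x')=c(x',x)\theta(x)$ for almost all its pairs $(x',x)$. We identify $\cS_1$ with $\ker y_2$ and $\cS_2$ with $\ker y_1$.

{\bf Claim 1.} Every $\cG$-equivariant measurable map $\theta$ from $X$ to a Grassmannian of a $k$-representation of $\bH$ is constant, and its value is an $\bH$-invariant subspace.

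{\it Proof of Claim 1.} Embed the Grassmannian in a projective space. The measure $\theta_*\mu$ is $\Lambda$-invariant. The subgroup of $\bH(\bar k)$ fixing its support pointwise is Zariski closed and normalised by $\Lambda$, hence normal. It is non-trivial by Theorem \ref{alg}(2), so it contains $\bH^0$. Thus $\theta$ is invariant under $\cR$ and under $\rho^{-1}(\bH^0)$, and is therefore constant. Its value is fixed by $\Lambda$, and so by $\bH$. \hfill$\square$

Fix an embedding $\bH\subset\GL(V)$, and let $\bH$ act by conjugation on $W=\End(V)/\End(V)^{\bH^0}$. Since $\bH^0$ is perfect, it has no non-trivial homomorphism to an abelian group, and so it fixes no line in $W$. Since its centraliser is trivial, each $g\in\Lambda\setminus\{e\}$ has non-zero image in $W$ and defines a point $[g]\in\mathbb P(W)$. For $g\in\bH(k)$, let $\|g\|$ be the larger of the operator norms of $g$ and $g^{-1}$ on $V$.

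{\bf Claim 2.} If $c$ does not descend to $\cS_1$, then there is a non-zero $\cS_1$-equivariant measurable map $x\mapsto\beta_x$ into the positive measures on $\mathbb P(W)$ of mass at most $1$.

{\it Proof of Claim 2.} For $u\in[\cS_2]$, acting on $y_2$, put $\delta(u)=\mu(\{x\mid c(ux,x)\neq e\})$.

Suppose first that there is a finite partition of the space of $\cS_2$ such that $\delta(u)\leq1/100$ for all $u$ in the subgroup $\Delta<[\cS_2]$ preserving each cell. The group $\Delta$ acts on $L^2(X,\ell^2\Lambda)$ through $c$. The vector $\xi$ of least norm in the closed convex hull of the orbit of $1\otimes\delta_e$ is invariant, and $\|\xi-1\otimes\delta_e\|^2\leq1/50$. So the function $|\xi(x)|$ on $\Lambda$ has a unique maximum point $b(x)$ on a $\Delta$-invariant set of positive measure. Intersecting this set with one cell, we get a set $B$ of positive measure on which $b$ is $\cS_2$-equivariant.

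By ergodicity there is a Borel map $r:X\to B$ which preserves $\cG$-classes and moves $y_1$ by an amount depending only on $y_1$. The map $x\mapsto c(r(x),x)^{-1}b(r(x))$ is then $\cS_2$-equivariant on all of $X$. So $c$ is cohomologous to a cocycle $c'$ which is trivial on $\cS_2$. For $s\in[\cS_1]$, the function $c'(sx,x)$ is $\cS_2$-invariant and hence depends only on $y_1$. This means that $c$ descends to $\cS_1$, contrary to our assumption.

Consequently, there are $u_n\in[\cS_2]$ which converge weakly to the identity and satisfy $\delta(u_n)>1/100$. Let $\beta^n_x$ be the point mass at $[c(u_nx,x)]$ if $c(u_nx,x)\neq e$, and zero otherwise. Let $\beta$ be a weak$^*$ cluster point of $(\beta^n)$ in the dual of $L^1(X,C(\mathbb P(W)))$. It is non-zero. If $s\in[\cS_1]$, then $s$ commutes with $u_n$, so
$$c(u_nsx,sx)=c(su_nx,u_nx)\,c(u_nx,x)\,c(sx,x)^{-1}.$$
The function $x\mapsto c(sx,x)$ takes countably many values. Hence $c(su_nx,u_nx)=c(sx,x)$ outside a set whose measure tends to $0$. It follows that $\beta_{sx}=c(sx,x)\beta_x$. \hfill$\square$

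{\bf Claim 3.} If $c$ does not descend to $\cS_1$, then there is a measurable function $f_1:X\to[1,\infty)$ with $\|c(x',x)\|\leq f_1(x')f_1(x)$ for almost all $(x',x)\in\cS_1$.

{\it Proof of Claim 3.} Let $(s_j)_{j\geq1}$ enumerate a countable subgroup of $[\cS_2]$ which generates $\cS_2$. Put
$$\bar\beta_x=\sum_j2^{-j}\,c(s_jx,x)^{-1}\beta_{s_jx}.$$
This map is $\cS_1$-equivariant, and its support is $\cG$-equivariant. In particular it is almost everywhere non-zero, and we normalise it to have mass $1$.

Let $\cA_x\subset\End(W)$ be the space of endomorphisms which preserve every line in the support of $\bar\beta_x$. By Claim 1, $\cA_x$ is constant and $\bH$-invariant. So the subgroup of $\bH(\bar k)$ fixing the support of $\bar\beta_x$ pointwise is normal. It cannot contain $\bH^0$, which fixes no line, so it is trivial. By Theorem \ref{alg}(2), the stabiliser of $\bar\beta_x$ is compact.

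By Theorem \ref{alg}(1) and measurable selection, we can write $\bar\beta_x=b(x)\beta^0_x$, where $b(x)\in\bH(k)$ and $\beta^0_x$ depends only on the orbit of $\bar\beta_x$. Then $\beta^0$ is $\cS_1$-invariant. For $(x',x)\in\cS_1$, the element $b(x')^{-1}c(x',x)b(x)$ lies in the compact stabiliser $L_x$ of $\beta^0_x$. Take $f_1(x)=\|b(x)\|\max_{g\in L_x}\|g\|$. \hfill$\square$

Suppose now that $c$ descends neither to $\cS_1$ nor to $\cS_2$. Let $f_1$ and $f_2$ be given by Claim 3 and its symmetric version. Choose $M$ with $\mu(\{f_j>M\})\leq1/8$ for $j=1,2$. For every $\gamma\in[\cS_1]\times[\cS_2]$, we then have $\|c(\gamma x,x)\|\leq M^4$ on a set of measure at least $1/2$.

Let this group act on $L^2(X,L^2(\bH(k)))$ through $c$ and left translation. Let $\Omega\subset\bH(k)$ be a compact set of positive Haar measure $|\Omega|$, and put $\Omega'=\{g\mid\|g\|\leq M^4\}\Omega$. Every vector in the orbit of $1\otimes1_\Omega$ has inner product at least $|\Omega|/2$ with $1\otimes1_{\Omega'}$. So the closed convex hull of this orbit contains a non-zero invariant vector $\eta$.

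As $[\cS_1]\times[\cS_2]$ generates $\cG$, the map $\eta$ is $\cG$-equivariant. Therefore $\int|\eta(x)|^2\,\mathrm d\mu(x)$ is a non-zero integrable function on $\bH(k)$ which is invariant under left translation by $\Lambda$. This forces $\Lambda$ to be relatively compact, a contradiction. \hfill$\blacksquare$

\subsection*{Proof of Theorem \ref{lintype}}
By Lemma \ref{perm}, it suffices to treat the orbit equivalence relation of an action $\Gamma\curvearrowright Z$ as in Definition \ref{linear}. Let $\mathbf M_i$ be the Zariski closure of the image of $\Gamma$ in $\GL_{d_i}(\bar K_i)$. Let $\Gamma_0<\Gamma$ be the intersection of the preimages of the groups $\mathbf M_i^0$. It is normal of finite index. Replace $Z$ by an ergodic component of $\Gamma_0$, and $\Gamma$ by the stabiliser of that component. This changes neither the stable isomorphism class of the relation nor the groups $\mathbf M_i^0$. So we may assume that $\Gamma_0$ is ergodic.

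The group $\mathbf M_i$ permutes the simple factors of the quotient of $\mathbf M_i^0$ by its radical. For each orbit $O$ of factors, let $\bH_O$ be the quotient of $\mathbf M_i$ by the kernel of its conjugation action on the product of the factors in $O$, taken modulo its centre. Then $\bH_O$ is elementary semisimple. The homomorphism $\rho_O:\Gamma\to\bH_O$ has finitely generated Zariski dense image. For fixed $i$, the joint kernel of the maps $\mathbf M_i\to\bH_O$ is virtually solvable. Hence the joint kernel of all the $\rho_O$ is amenable, and its orbit equivalence relation is hyperfinite by \cite{OW80}.

It remains to show that each $\rho_O$ defines a prime cocycle. Fix a faithful linear representation of $\bH_O$. The matrix entries of $\rho_O(\Gamma)$ generate a finitely generated domain. The coefficients of the characteristic polynomials of these matrices form an infinite set. Otherwise they would be constant on $\bH_O^0$, which would then be unipotent. By Lemma \ref{BG}, the domain embeds into a local field $k$ in which this set is unbounded. Then $\rho_O(\Gamma)$ is not relatively compact. Its Zariski closure over $k$ is again elementary semisimple, and the preimage of the identity component contains $\Gamma_0$. Proposition \ref{primecoc} applies. \hfill$\blacksquare$

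\begin{remark}\label{onefactor}
The proof uses at most one prime cocycle for each simple factor of the groups $\mathbf M_i^0$ modulo their radicals. By Lemma \ref{perm}, the number of these factors bounds the number of primes in Corollary \ref{B}(1), uniformly over all actions of $\Gamma$. In particular, if there is exactly one simple factor, then every non-stable free ergodic p.m.p. action of $\Gamma$ has a prime orbit equivalence relation.
\end{remark}

\end{document}
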